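\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\allowdisplaybreaks
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title[Two-weight bounds of strong and weak type]{Two-weight bounds of strong and weak type for singular integrals and their maximal truncations}
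\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the pairs of Radon measures on $\R^d$ for which a singular integral with a smooth elliptic kernel, such as the vector Riesz transform or the Beurling transform, satisfies
\[
 T:L^p(\si)\to L^q(w)\qquad\text{or}\qquad T:L^p(\si)\to L^{q,\infty}(w).
\]
All dimensions and all exponents $1<p,q<\infty$ are allowed, and there is no doubling, $A_\infty$ or energy hypothesis. The norm is comparable to the constants in quadratic testing conditions on indicators of cubes. Both results are cases of a testing theorem for pairs of Banach function spaces.

By applying this theorem to measures carried by graphs in $\R^{d+1}$, we also characterize the strong and weak type inequalities for the maximal truncations of $T$, for measures without common atoms.
\end{abstract}

\maketitle

\section{Introduction and statements of the main results}

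For a single weight, the behaviour of the classical singular integrals is governed by Muckenhoupt's $A_p$ condition \cite{CF,HMW}, and good upper bounds for their norms are known. The $A_2$ theorem \cite{Hy12} was refined by Hyt\"onen and P\'erez \cite{HP} to
\[
 \|T\|_{L^2(w)\to L^2(w)}\lesssim [w]_{A_2}^{1/2}\big([w]'_{A_\infty}+[w^{-1}]'_{A_\infty}\big)^{1/2},
\]
from which they deduced that the norm can be much smaller than $[w]_{A_2}$. Their proof passes through a testing theorem for dyadic model operators \cite{HPTV}, and the $A_\infty$ constants serve to estimate the testing constants. Behind such bounds lies the two-weight problem, which goes back to Muckenhoupt and Wheeden \cite{MW}: to determine the strong and the weak type norms of the singular integral itself, for two unrelated weights. In this paper we do so for smooth elliptic kernels.

\subsection{The strong and weak type theory}

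Sawyer characterized the two-weight inequalities for maximal functions and fractional integrals by testing on indicators of cubes \cite{Sa82,Sa88}. For the Hilbert transform on $L^2$, the corresponding theorem is due to Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{La14}; common atoms were included by Hyt\"onen \cite{Hy18}. There are two obstacles to going further.

First, these proofs use the monotonicity of the kernel $1/x$ to verify an energy condition. In higher dimensions this condition has been imposed as a hypothesis \cite{SSU} or verified in special geometries, most recently when one measure lives on a $C^{1,\mathrm{Dini}}$ curve \cite{LSSW}. It is not necessary in general; see the discussion in \cite{HLS}.

Second, conditions on single cubes do not suffice in $L^p$ for $p\ne2$ \cite{ALSU}. Following Vuorinen's theorem for dyadic shifts \cite{Vu}, Hyt\"onen and Vuorinen \cite{HV} conjectured that \emph{quadratic} testing conditions suffice for the Hilbert transform. Sawyer and Wick proved results of this kind for doubling measures \cite{SW1}, and for the Hilbert transform with $4/3<p<4$, no common atoms and an additional energy hypothesis \cite{SW2}.

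We now describe our setting. Let $\si,w$ be Radon measures on $\R^d$. Distances are taken in the maximum norm, and cubes are half-open with sides parallel to the axes. A \emph{smooth kernel} of order $s>0$ is a real function, smooth off the diagonal, with
\begin{equation}\label{eq:kernel}
 |\partial_x^\alpha K(x,y)|+|\partial_y^\alpha K(x,y)|\le C_\alpha|x-y|^{-s-|\alpha|}\qquad\text{for all }\alpha .
\end{equation}
Kernels with finitely many components are treated componentwise, the constants below being summed over the components. Such a kernel is \emph{elliptic} if $|K(x,y)|\ge c|x-y|^{-s}$.

Fix a smooth $0\le\phi\le1$ that equals $1$ for $|x|\le\frac12$ and $0$ for $|x|\ge1$, and put
\[
 T_{\eps,R}f(x)=\int K(x,y)\Big[\phi\Big(\frac{x-y}R\Big)-\phi\Big(\frac{x-y}\eps\Big)\Big]f(y)\ud\si(y),\qquad 0<\eps<R.
\]
The adjoint $T_{\eps,R}^*$ is an integral against $w$. An inequality for $T$ means the same inequality for all $T_{\eps,R}$, with a uniform constant.

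Let $X$ and $Y$ be function spaces over $\si$ and $w$, with associate spaces $X'$ and $Y'$. We abbreviate
\[
 \|\{f_i\}\|_X:=\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_X,\qquad \Theta(Q):=\frac{\si(Q)}{\ell(Q)^s}.
\]
The \emph{testing constants} $\fT,\fT^*$ and the \emph{Muckenhoupt constant} $\cA$ are the best constants in
\begin{align}
 \|\{a_i\chi_{Q_i}T\chi_{Q_i}\}\|_Y&\le\fT\,\|\{a_i\chi_{Q_i}\}\|_X,\label{eq:test}\\
 \|\{a_i\chi_{Q_i}T^*\chi_{Q_i}\}\|_{X'}&\le\fT^*\|\{a_i\chi_{Q_i}\}\|_{Y'},\label{eq:dualtest}\\
 \|\{a_i\Theta(Q_i)\chi_{Q_i^*}\}\|_Y&\le\cA\,\|\{a_i\chi_{Q_i}\}\|_X.\label{eq:Muck}
\end{align}
Here $(Q_i)$ is any finite sequence of cubes, the $a_i$ are numbers, and $Q_i^*$ is any translate of $Q_i$ with $\ell(Q_i)\le\dist(Q_i,Q_i^*)\le3\ell(Q_i)$. Let $\fT_{\rm glob}$ be the constant in \eqref{eq:test} when the cutoff in front of $T$ is omitted.

\begin{theorem}\label{thm:main}
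Let $K$ be a smooth kernel, $\si,w$ arbitrary Radon measures on $\R^d$, and $1<p,q<\infty$. Let $X=L^p(\si)$, and let $Y$ be either $L^q(w)$ or $L^{q,\infty}(w)$. Then
\begin{equation}\label{eq:main}
 \fT+\fT^*\lesssim\|T\|_{X\to Y}\lesssim\cA+\fT+\fT^* .
\end{equation}
If $K$ is elliptic, then
\begin{equation}\label{eq:elliptic}
 \|T\|_{X\to Y}\eqsim\cA+\fT+\fT^*\eqsim\fT_{\rm glob}+\fT^* .
\end{equation}
The implied constants do not depend on the measures.
\end{theorem}

Thus the type of characterization proposed in \cite{HV} is valid for the Riesz transforms in every dimension, and it extends to the weak type. No Poisson tails and no weak boundedness property are required. In part of the range, single cubes suffice.

\begin{corollary}\label{cor:scalar}
If $p\le2\le q$, it is enough to require \eqref{eq:dualtest} and \eqref{eq:Muck} for one cube at a time. The same holds for \eqref{eq:test} unless $Y=L^{2,\infty}(w)$. In particular, an elliptic $T$ maps $L^2(\si)$ into $L^{2,\infty}(w)$ if and only if
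\begin{gather*}
 \si(Q)w(Q^*)\le C\ell(Q)^{2s},\qquad \int_Q|T^*\chi_Q|^2\ud\si\le Cw(Q),\\
 w\Big\{\sum_ia_i\chi_{Q_i}|T\chi_{Q_i}|^2>1\Big\}\le C\sum_ia_i\si(Q_i)\qquad(a_i\ge0).
\end{gather*}
\end{corollary}

\subsection{General function spaces}

Our Banach function spaces have the Fatou property, and they and their associates contain the indicators of cubes. Let $M$ be the maximal operator of a dyadic grid, with averages taken with respect to the underlying measure. We call $X$ \emph{admissible} if
\begin{enumerate}
\item for some $r>1$, the operator $M_rf=(M|f|^r)^{1/r}$ is bounded on $X$ and $M$ is bounded on $X'$, uniformly over all grids;
\item for some $2\le t<\infty$, the space $X$ is $t$-concave, that is,
\[
 \Big(\sum_i\|f_i\|_X^t\Big)^{1/t}\le C\Big\|\Big(\sum_i|f_i|^t\Big)^{1/t}\Big\|_X .
\]
\end{enumerate}
The Lorentz spaces $L^{p,a}$ with $1<p<\infty$ and $1\le a<\infty$ are admissible, in an equivalent norm, with constants independent of the measure. Indeed, (1) follows from Doob's inequality and interpolation, and (2) is in \cite{Cr}. Taking $Y'=L^{q'}(w)$ or $L^{q',1}(w)$, we see that Theorem~\ref{thm:main} is contained in the following result.

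\begin{theorem}\label{thm:general}
The conclusions of Theorem~\ref{thm:main} hold whenever $X$ and $Y'$ are admissible. Moreover, \eqref{eq:main} holds for each truncation $T_{\eps,R}$ separately.
\end{theorem}

\subsection{Maximal truncations}

Let $T_\natural f=\sup_{\eps<R}|T_{\eps,R}f|$. A \emph{linearization} is an operator $Lf(x)=T_{\eps(x),R}f(x)$, where $R$ is constant and $\eps(\cdot)$ is a Borel function with finitely many values in $(0,R/2]$. Let $\fT_\natural$ and $\fT_\natural^*$ be the best constants such that, for all linearizations,
\begin{align*}
 \|\{a_i\chi_{Q_i}L\chi_{Q_i}\}\|_Y&\le\fT_\natural\|\{a_i\chi_{Q_i}\}\|_X,\\
 \|\{a_i\chi_{Q_i}L^*\chi_{Q_i\cap\{\eps(\cdot)<t_i\}}\}\|_{X'}&\le\fT_\natural^*\|\{a_i\chi_{Q_i}\}\|_{Y'}\qquad(t_i>0).
\end{align*}

\begin{theorem}\label{thm:maximal}
In the situation of Theorem~\ref{thm:main}, suppose that $\si$ and $w$ have no common atoms. Then
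\[
 \fT_\natural+\fT_\natural^*\lesssim\|T_\natural\|_{X\to Y}\lesssim\cA+\fT_\natural+\fT_\natural^*,
\]
and the last two quantities are comparable if $K$ is elliptic. In particular, for elliptic $K$ and $p\le2\le q$, we have $T_\natural:L^p(\si)\to L^q(w)$ if and only if
\begin{gather*}
 \si(Q)^{1/p'}w(Q^*)^{1/q}\le C\ell(Q)^s,\qquad \|\chi_QT_\natural\chi_Q\|_{L^q(w)}\le C\si(Q)^{1/p},\\
 \int_QT_\natural(f\chi_Q)\ud w\le C\|f\|_{L^p(\si)}w(Q)^{1/q'}.
\end{gather*}
\end{theorem}

Conditions of the latter form were introduced by Lacey, Sawyer and Uriarte-Tuero \cite{LSU}. Their strong type characterization, for maximal truncations of the Hilbert transform, assumes that $\si$ is doubling and tests on all subsets of $Q$.

We conclude the introduction with a few words on the proof. Random grids and good cubes, due to Nazarov, Treil and Volberg \cite{NTV}, reduce the problem to one triangular sum. A separation argument in the tradition of Maurey and Rubio de Francia \cite{RdF} (see also \cite{KLW}) moves this sum into a Hilbert space.

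There, after a correction, the testing functions of a cube and of its child differ by a polynomial. The difficulty is that a polynomial can be large on a cube and yet tiny on the support of $w$. We sort the finitely many polynomial directions by their degree of degeneracy and estimate each group by a convexity argument. This step, in Sections~\ref{sec:tree} and~\ref{sec:bands}, replaces the energy condition. Polynomial cancellation was brought into two-weight theory in \cite{RSW}, and our penalized forms were suggested by the regularized Gram matrices of Culiuc and Treil \cite{CT}. The selection of doubling cubes is a familiar device of non-homogeneous analysis; compare \cite{HLS}.

\section{The function spaces and the Muckenhoupt constant}

We only use dyadic grids in which every bounded set lies in some cube. Fix such a grid. We write $\ave f_I$ for the $\si$-average (zero if $\si(I)=0$), $\hat I$ for the parent of $I$, and $I'$ for a generic child. Let
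\[
 \Delta_If=\sum_{I'}\ave f_{I'}\chi_{I'}-\ave f_I\chi_I,\qquad \Delta_{\sC}=\sum_{I\in\sC}\Delta_I .
\]
We use the following known result, valid for arbitrary $\si$ \cite{Ja,La17,TTV}. If $[U]:=\sup_I\ave U_I\ave{U^{-1}}_I<\infty$, then $M$ and all operators $\sum_I\epsilon_I\Delta_I$ with $|\epsilon_I|\le1$ are bounded on $L^2(U\si)$, with norms controlled by $[U]$. Averaging over signs gives, for disjoint families $\sC_j$,
\begin{equation}\label{eq:weighted}
 \Big\|\sum_j\Delta_{\sC_j}f\Big\|_{L^2(U\si)}^2\lesssim\sum_j\|\Delta_{\sC_j}f\|_{L^2(U\si)}^2\lesssim\|f\|_{L^2(U\si)}^2 .
\end{equation}

\begin{lemma}\label{lem:weights}
Let $X$ be admissible, $\tau=1+1/r$, and $\|F\|_X=1$. There is a convex set $\mathscr U$ of positive weights such that
\begin{equation}\label{eq:norming}
 \|h\|_X^2\le4\sup_{U\in\mathscr U}\int h^2U\ud\si\qquad\text{for all }h,
\end{equation}
and every $U\in\mathscr U$ satisfies $\int F^2U\ud\si\le4$ and, with $\mu=U\si$,
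\begin{equation}\label{eq:regular}
 [U]\le C_X,\qquad \Big(\frac{\si(I)}{\si(L)}\Big)^\tau\le C_X\frac{\mu(I)}{\mu(L)}\quad(I\subseteq L,\ \si(L)>0).
\end{equation}
Apart from the last inequality, the same holds with $X'$ in place of $X$.
\end{lemma}

\begin{proof}
Let $\Phi=\sum_{n\ge0}(2\|M_r\|)^{-n}M_r^n|F|$. Then $\Phi\ge|F|$, $\Phi>0$, $\|\Phi\|_X\le2$ and $M_r\Phi\lesssim\Phi$. Let $\mathscr U$ consist of the quotients $U=\Xi/\Phi$, where
\[
 \Xi>0,\qquad\|\Xi\|_{X'}\le2,\qquad M\Xi\le2\|M\|_{X'\to X'}\Xi .
\]
This set is convex, and $\int F^2U\le\int\Phi\Xi\le4$. By the same iteration, each function of norm one in $X'$ is dominated by such a $\Xi$. Hence \eqref{eq:norming} follows from $(\int|h|\Xi)^2\le\int h^2U\int\Phi\Xi$.

We have $\ave U_L\lesssim\inf_L\Xi/\inf_L\Phi$ and $\ave{U^{-1}}_L\lesssim\inf_L\Phi/\inf_L\Xi$, so $[U]\lesssim1$. Finally, $\ave U_I\ge\inf_L\Xi/\ave\Phi_I$ and $\ave\Phi_I\le\ave{\Phi^r}_I^{1/r}\lesssim(\si(L)/\si(I))^{1/r}\inf_L\Phi$. This proves \eqref{eq:regular}. For $X'$, use $M$ in place of $M_r$.
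\end{proof}

The lemma transfers the weighted $L^2$ inequalities to both $X$ and $X'$. In either space,
\begin{equation}\label{eq:mart}
 \|\{Mf_i\}\|+\|\{\Delta_{\sC_j}f_i\}_{i,j}\|\lesssim\|\{f_i\}\|,\qquad
 \Big\|\sum_j\Delta_{\sC_j}f\Big\|\lesssim\|\{\Delta_{\sC_j}f\}\| .
\end{equation}

We need three further facts. The Grothendieck--Krivine theorem \cite[Theorem 1.f.14]{LT} says that every bounded linear operator $S$ between Banach lattices satisfies
\begin{equation}\label{eq:Krivine}
 \|\{Sf_i\}\|\le K_G\|S\|\,\|\{f_i\}\| .
\end{equation}
This already gives the lower bound in \eqref{eq:main}. Next, a $t$-concave function space has order continuous norm \cite{LT}, so dominated convergence holds in $X$. Finally, if $E_i$ are random sets with $\mathbb P(x\in E_i)\le\eta$ for all $x$ and $i$, then
\begin{equation}\label{eq:random}
 \mathbb E\|\{\chi_{E_i}f_i\}\|_X\lesssim\eta^{1/t}\|\{f_i\}\|_X .
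\end{equation}
This follows from $t$-concavity, since $\mathbb E(\sum\chi_{E_i}f_i^2)^{t/2}\le\eta(\sum f_i^2)^{t/2}$ pointwise.

The Muckenhoupt constant is used through the operators
\[
 A_\rho f(x)=\frac1{\rho^{s}}\int_{0<|x-y|\le\rho}f(y)\ud\si(y),\qquad
 B_\rho f(x)=\int_{|x-y|\ge\rho}\frac{\rho f(y)}{|x-y|^{s+1}}\ud\si(y).
\]

\begin{lemma}\label{lem:Muck}
For all $\rho_i>0$, we have $\|\{A_{\rho_i}f_i\}\|_Y+\|\{B_{\rho_i}f_i\}\|_Y\lesssim\cA\|\{f_i\}\|_X$.
\end{lemma}

\begin{proof}
If $f\ge0$ and $\ell$ is a power of $2$, then
\[
 \frac1{\ell^{s}}\int_{2\ell\le|x-y|<4\ell}f(y)\ud\si(y)\le\sum_{\substack{j\in\mathbb Z^d\\2\le|j|\le4}}\ \sum_{\ell(I)=\ell}\ave f_I\Theta(I)\chi_{I+\ell j}(x).
\]
For fixed $j$ the cubes $I+\ell j$ are disjoint. So \eqref{eq:Muck} and \eqref{eq:mart} give the assertion for these annular averages, with any choice of scales $\ell_i$. Both $A_\rho$ and $B_\rho$ are dominated by sums of annular averages with geometrically decreasing coefficients.
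\end{proof}

Conversely, $\Theta(Q)\chi_{Q^*}\lesssim A_{5\ell(Q)}\chi_Q$. The estimate for $A_\rho$ is self-dual, so $\cA$ changes by a bounded factor when $(\si,w,X,Y)$ is replaced by $(w,\si,Y',X')$. The hypotheses of Theorem~\ref{thm:general} are therefore symmetric.

\section{The testing theorem for singular integrals}\label{sec:reduction}

In this section we reduce the upper bound in \eqref{eq:main}, for admissible $X$ and $Y'$, to a key estimate in a Hilbert space. Fix a truncation, and denote it by $T$ and its kernel by $K$. This kernel is bounded and satisfies \eqref{eq:kernel} uniformly in the truncation. We may assume $\cA+\fT+\fT^*<\infty$. Since $|Tf|\le C_{\eps,R}A_R|f|$, we know a priori that $\|T\|=\|T\|_{X\to Y}$ is finite.

\subsection{Reduction to a dyadic version}

Let $\sD$ and $\sD'$ be independent standard random dyadic grids \cite{Hy12,NTV}. Each generation is a uniformly distributed translate of the usual one, and almost surely every bounded set lies in a cube of the grid. Averages and martingale differences are taken with respect to $\si$ in $\sD$, and with respect to $w$ in $\sD'$. Write $n(I,J)=\log_2(\ell(I)/\ell(J))$.

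Given $\gamma\in(0,\frac14]$ and an integer $n_0\ge2$, a cube $J\in\sD'$ is \emph{good} if
\begin{equation}\label{eq:good}
 \dist(J,\partial I)\ge2^{-\gamma n(I,J)}\ell(I)\qquad\text{for all $I\in\sD$ with }n(I,J)\ge n_0 .
\end{equation}
Good cubes of $\sD$ are defined symmetrically. A given cube is bad with probability at most $C_\gamma2^{-\gamma n_0}$. For a finite family $\sJ\subset\sD'$ of good cubes and $I\in\sD$, we write
\[
 J\Subset I\quad\text{if}\quad J\in\sJ,\quad J\subset I,\quad n(I,J)\ge n_0 .
\]

\begin{proposition}\label{prop:dyadic}
Let $\gamma$ be small enough, depending on $d$, $s$ and the admissibility constants of $X$. Let $Q_0\in\sD$, let $f$ be a finite sum of martingale differences on subcubes of $Q_0$, and put
\[
 \Psi_J=\sum_{I:\,J\Subset I\subsetneq Q_0}\big(\ave f_I-\ave f_{\hat I}\big)\Delta_JT\chi_I .
\]
Then, with a constant that may depend on $\gamma$ and $n_0$,
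\[
 \Big|\sum_{J\in\sJ}\int\Psi_J\,\Delta_Jg\ud w\Big|\lesssim(\cA+\fT)\|f\|_X\|g\|_{Y'} .
\]
\end{proposition}

\begin{proof}[Proof of \eqref{eq:main}, assuming Proposition~\ref{prop:dyadic}]
Fix $\gamma$ for which both the proposition and its dual version hold. Let $f,g$ be bounded, with bounded supports and $\|f\|_X=\|g\|_{Y'}=1$. Choose $Q_0'\in\sD'$ containing both supports, and then $Q_0\in\sD$ containing $Q_0'$. Put $f^\circ=f-\ave f_{Q_0}\chi_{Q_0}$ and $g^\circ=g-\ave g_{Q_0'}\chi_{Q_0'}$. Testing on single cubes gives
\[
 |\ave{Tf,g-g^\circ}|+|\ave{T(f-f^\circ),g^\circ}|\lesssim\fT^*+\fT .
\]
It remains to estimate $\ave{Tf^\circ,g^\circ}$.

The martingale expansions of $f^\circ$ and $g^\circ$ converge unconditionally in norm, by \eqref{eq:mart} and dominated convergence. By \eqref{eq:mart}, \eqref{eq:random} and independence, deleting the bad cubes from both expansions causes an expected error of at most $C2^{-\gamma n_0/t}\|T\|$, with $C$ independent of $n_0$.

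Let $f_k$ be the sum of $\Delta_If$ over the good $I\subseteq Q_0$ of side $2^{-k}$, and define $g_l$ in the same way. On a cube $I\in\sD$ of side $2^{-k-1}$, the function $f_k$ has a constant value $d_I$. We estimate $\sum_{k,l\le k_1}\ave{Tf_k,g_l}$ uniformly in $k_1$.

\emph{Separated scales.} Let $n=l-k-1\ge n_0$. A good cube $J$ of side $2^{-l}$ lies in a cube $I\in\sD$ of side $2^{-k-1}$, at distance at least $\rho=2^{-\gamma n}\ell(I)\ge2\ell(J)$ from its complement. Since $\Delta_Jg$ has mean zero,
\[
 \big|\ave{Tf_k,\Delta_Jg}-d_I\ave{T\chi_I,\Delta_Jg}\big|\lesssim2^{-(1-\gamma)n}\int B_\rho|f_k|\,|\Delta_Jg|\ud w .
\]
By Lemma~\ref{lem:Muck} and \eqref{eq:mart}, these errors sum to $O(2^{-n/2}\cA)$ for each $n$. The main terms add up to the sum in Proposition~\ref{prop:dyadic} for the function $\sum_{k\le k_1}f_k$. The range $k>l+n_0$ is symmetric.

\emph{Comparable scales.} Fix the value of $l-k\in[-n_0,n_0]$, and let $\ell(J)=2^{-l}$. As above,
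\[
 |\ave{T(f_k\chi_{(3J)^c}),\Delta_Jg}|\lesssim\int B_{\ell(J)}|f_k|\,|\Delta_Jg|\ud w,
\]
and these terms sum to $O(\cA)$.

Let $0<\eta<2^{-n_0}$, and let $\Sigma_k$ be the $\eta2^{-k}$-neighbourhood of the boundaries of the cubes of $\sD$ of side $2^{-k-1}$. By \eqref{eq:Krivine} and the bounded overlap of the cubes $3J$ in one generation,
\[
 \sum_J|\ave{T(f_k\chi_{3J}),\chi_{\Sigma_k}\Delta_Jg}|\lesssim\|T\|\,\|\{\chi_{\Sigma_k}\Delta_Jg\}_{J\in\sD'}\|_{Y'} .
\]
The expectation of the right side over $\sD$ is $O(\eta^{1/t}\|T\|)$, by \eqref{eq:random}.

Finally, let $x\in J\setminus\Sigma_k$, and let $I\in\sD$ be the cube of side $2^{-k-1}$ containing $x$. Then $\chi_{3J}-\chi_I$ is supported in $\{y:\eta2^{-k}\le|x-y|\le2^{n_0+1-k}\}$, so
\[
 |T(f_k\chi_{3J})(x)|\le|d_IT\chi_I(x)|+C_{\eta,n_0}B_{\eta2^{-k}}|f_k|(x).
\]
Integration against $|\Delta_Jg|$ and summation give at most $C\fT+C_{\eta,n_0}\cA$.

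Taking expectations and then the supremum over $f,g$, we obtain
\[
 \|T\|\le C_{\eta,n_0}(\cA+\fT+\fT^*)+C\big(2^{-\gamma n_0/t}+n_0\eta^{1/t}\big)\|T\| .
\]
Choose $n_0$ large and then $\eta$ small, and absorb the last term.
\end{proof}

\subsection{Reduction to a Hilbert space}

Until the end of Section~\ref{sec:key}, the letters $I,L,Q,D$ denote cubes of $\sD$ contained in $Q_0$. We may assume that $\si(Q_0)>0$ and that $J\Subset Q_0$ for all $J\in\sJ$. Since $\tau<2$, we can fix $N$ with
\begin{equation}\label{eq:N}
 N(2-\tau)\ge2s+1,\qquad N\ge d+s+1 .
\end{equation}

We define a tree $\sS$ of stopping cubes with root $Q_0$. The children $D'$ of $D\in\sS$ are the maximal cubes $D'\subsetneq D$ with $\si(D')\ge2^{-Nn(D,D')}\si(D)$. A prime on the letter $D$ always refers to this tree. Let $\sC(D)$ consist of the cubes $I\subseteq D$ contained in no $D'$. Thus
\begin{equation}\label{eq:corona}
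 \si(I)\le2^{-Nn(D,I)}\si(D),\qquad I\in\sC(D).
\end{equation}
As $N>d$, the cubes $D'$ cover $D$ up to a $\si$-null set. Hence
\[
 f^D:=\Delta_{\sC(D)}f=\sum_{D'}\big(\ave f_{D'}-\ave f_D\big)\chi_{D'} .
\]
Put $F=(\sum_{D\in\sS}(Mf^D)^2)^{1/2}$. By \eqref{eq:mart}, $\|F\|_X\lesssim\|f\|_X$.

To accommodate common atoms, define
\[
 \xi_J=\sum_{J'}\frac{w(J\setminus J')}{w(J)}\chi_{J'},\qquad\text{so that}\qquad|\Delta_Jh|\le\xi_J\osc_Jh\quad w\text{-a.e.}
\]
Here $\osc_Jh=\sup_Jh-\inf_Jh$, and $\xi_J=0$ if $w(J)=0$. Finally, let
\[
 h_I^2=\sum_{J\Subset I}|\Delta_JT\chi_I|^2+\Theta(I)^2\max_{J\Subset I}\xi_J^2 .
\]

\begin{proposition}\label{prop:key}
Let $\mu=U\si$ satisfy \eqref{eq:regular}, and let $\nu$ be a measure with bounded density with respect to $w$. Suppose that
\begin{equation}\label{eq:hyp}
 \int h_I^2\ud\nu\le\mu(I)\qquad\text{for all }I .
\end{equation}
If $\gamma$ is small enough, depending on $d,s,\tau,C_X$, then
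\begin{equation}\label{eq:key}
 \sum_{J\in\sJ}\int\Psi_J^2\ud\nu\lesssim\int F^2\ud\mu .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:dyadic}, assuming Proposition~\ref{prop:key}]
For distinct $x,z\in I$ we have $\si(I)\le\si(I\setminus\{x\})+\si(I\setminus\{z\})$. Take $x\in J'$ and integrate over $z\in J\setminus J'$ with respect to $w$. This gives
\[
 \Theta(I)\xi_J\le A_{\ell(I)}\chi_I+M(A_{\ell(I)}\chi_I),\qquad J\Subset I,
\]
where $M$ refers to $\sD'$ and $w$. So \eqref{eq:test}, Lemma~\ref{lem:Muck} and \eqref{eq:mart} in $Y$ give
\begin{equation}\label{eq:hI}
 \|\{a_Ih_I\}\|_Y\le\mathcal N\|\{a_I\chi_I\}\|_X\qquad\text{for any }\mathcal N>C(\cA+\fT).
\end{equation}

Let $G=(\sum_{J\in\sJ}|\Delta_Jg|^2)^{1/2}$, and normalize $\|F\|_X=\|G\|_{Y'}=1$. Take $\mathscr U$ from Lemma~\ref{lem:weights}. Let $\mathscr V$ be the convex set of bounded $u\ge0$ with $\int_{\{G>0\}}G^2u^{-1}\ud w\le1$. For bounded $h\ge0$, taking $u$ proportional to $G/(h+\delta)$ and letting $\delta\to0$ shows that
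\begin{equation}\label{eq:V}
 \inf_{u\in\mathscr V}\int h^2u\ud w\le\Big(\int hG\ud w\Big)^2\le\|h\|_Y^2 .
\end{equation}

Only finitely many $h_I$ are nonzero, and the corresponding cubes have $\si(I)>0$. Consider the convex set of vectors, indexed by these cubes,
\[
 \Big(\int h_I^2u\ud w-5\mathcal N^2\int_IU\ud\si\Big)_I,\qquad u\in\mathscr V,\quad U\in\mathscr U .
\]
We claim that it meets the open negative orthant. Otherwise, separation gives numbers $a_I$, not all zero, such that
\[
 \int\sum_Ia_I^2h_I^2\,u\ud w\ge5\mathcal N^2\int\sum_Ia_I^2\chi_I\,U\ud\si\qquad\text{for all }u,U.
\]
By \eqref{eq:V} and \eqref{eq:norming}, this implies $\|\{a_Ih_I\}\|_Y^2\ge\frac54\mathcal N^2\|\{a_I\chi_I\}\|_X^2$, contrary to \eqref{eq:hI}.

Hence \eqref{eq:hyp} holds with $\nu=uw/(5\mathcal N^2)$ for some $u\in\mathscr V$ and $U\in\mathscr U$. By Cauchy--Schwarz and \eqref{eq:key},
\[
 \Big|\sum_J\int\Psi_J\Delta_Jg\ud w\Big|^2\le\sum_J\int\Psi_J^2u\ud w\lesssim\mathcal N^2\int F^2U\ud\si\le4\mathcal N^2.\qedhere
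\]
\end{proof}

\section{An inequality for quadratic forms on a tree}\label{sec:tree}

Consider a countable rooted tree with root $o$, and write $D'$ for the children of $D$. For a symmetric bilinear form $R$ on a real vector space, we write $R(v)=R(v,v)$. For a family of numbers or forms, put $\partial R_D=R_D-\sum_{D'}R_{D'}$. The family is \emph{superadditive} if $\partial R_D\ge0$ for all $D$.

\begin{lemma}\label{lem:tree}
Let $\mu_D>0$ be superadditive numbers. Let $R_D\ge\widetilde R_D\ge0$ be two superadditive families of forms that vanish for all but finitely many $D$, and put $E_D=R_D-\widetilde R_D$. Suppose that vectors $v_D$ and numbers $0\le\eps_D\le1$ satisfy
\[
 R_D(v_D)\le\mu_D,\qquad\sum_{D'}R_{D'}(v_{D'}-v_D)\le\eps_D^2\mu_D .
\]
Let $c_D\ge0$ be numbers whose sum over the subtree rooted at $D$ is at most $\mu_D$, for each $D$. Then, for every vector $b$, the numbers $Z_D=E_D(v_D,b)/\mu_D$ satisfy
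\[
 \sum_D\sum_{D'}\mu_{D'}(Z_{D'}-Z_D)^2+\sum_Dc_DZ_D^2\lesssim\Gamma:=R_o(b)+\sum_D\eps_DE_D(b),
\]
with an absolute constant.
\end{lemma}

\begin{proof}
Put $x_D=E_D(v_D,b)$, $S_D=R_D+\widetilde R_D$, $a_D=(\partial S_D)(v_D)^{1/2}$ and $y_D=(\partial S_D)(b)^{1/2}$. Then
\[
 \mu_DZ_D^2\le E_D(b),\qquad\sum_Dy_D^2\le2\Gamma,\qquad\sum_{D'}E_{D'}(b)\le E_D(b)+y_D^2 .
\]
Since $\partial x_D=(\partial E_D)(v_D,b)-\sum_{D'}E_{D'}(v_{D'}-v_D,b)$, Cauchy--Schwarz gives
\[
 |\partial x_D|\le a_Dy_D+\eps_D\mu_D^{1/2}\big(E_D(b)^{1/2}+y_D\big).
\]
With $\Sigma=\sum_D(c_D+a_D^2)Z_D^2$, which is a finite sum, it follows that
\begin{equation}\label{eq:drift}
 \sum_D|Z_D\,\partial x_D|\lesssim\Sigma^{1/2}\Gamma^{1/2}+\Gamma .
\end{equation}

Let $m_D$ be any numbers with $\mu_D\le m_D\le4\mu_D$, and $W_D=x_D/m_D$. Expanding the square, we find
\[
 \sum_{D'}m_{D'}(W_{D'}-W_D)^2+W_D^2\,\partial m_D=\sum_{D'}m_{D'}W_{D'}^2-m_DW_D^2+2W_D\,\partial x_D .
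\]
The first two terms on the right telescope. Therefore
\begin{equation}\label{eq:telescope}
 \sum_D\sum_{D'}m_{D'}(W_{D'}-W_D)^2+\sum_DW_D^2\,\partial m_D\le2\sum_D|Z_D\,\partial x_D| .
\end{equation}

We use this twice. First let $m_D$ be $\mu_D+S_D(v_D)$ plus the sum of the numbers $c$ over the subtree rooted at $D$. The hypotheses give
\[
 \sum_{D'}S_{D'}(v_{D'})\le\sum_{D'}S_{D'}(v_D)+6\eps_D\mu_D,\qquad\text{so}\qquad\partial m_D\ge c_D+a_D^2-6\eps_D\mu_D .
\]
Since $\sum_D\eps_D\mu_DZ_D^2\le\Gamma$, the estimates \eqref{eq:drift} and \eqref{eq:telescope} yield $\Sigma\lesssim\Sigma^{1/2}\Gamma^{1/2}+\Gamma$. Thus $\Sigma\lesssim\Gamma$. Now \eqref{eq:drift} and \eqref{eq:telescope} with $m_D=\mu_D$ bound the remaining sum.
\end{proof}

\section{Proof of the key estimate \eqref{eq:key}}\label{sec:key}

Let $\mathcal H=\bigoplus_{J\in\sJ}L^2(\nu)$. We regard a bounded function $h$ on $Q_0$ as the vector $(\Delta_Jh)_J\in\mathcal H$. The forms
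\[
 H_I(a,b)=\sum_{J\Subset I}\int a_Jb_J\ud\nu
\]
are superadditive on the dyadic tree. Fix a unit vector $b\in\mathcal H$. We have to show that
\begin{equation}\label{eq:Lambda}
 \Lambda:=\sum_{I\subsetneq Q_0}\big(\ave f_I-\ave f_{\hat I}\big)H_I(T\chi_I,b)\quad\text{satisfies}\quad|\Lambda|\lesssim\|F\|_{L^2(\mu)} .
\end{equation}

\subsection{Size estimates}

Put $\omega_J=\int\xi_J^2\ud\nu$, and
\[
 \omega(I)=\sum_{J\Subset I}2^{-n(I,J)}\omega_J,\qquad
 \Omega(I)=\sup_n\sum_{\substack{J\Subset I\\n(I,J)=n}}\omega_J,\qquad
 \beta(I)=\frac{\si(3I\cap Q_0)}{\ell(I)^s}.
\]
Then $\omega\le2\Omega$, the function $\Omega$ increases with the cube, and $\sum_{I'}\omega(I')\le2\omega(I)$. We may assume $\omega(Q_0)>0$, since otherwise $\Lambda=0$. By \eqref{eq:hyp},
\begin{equation}\label{eq:hyp2}
 H_I(T\chi_I)\le\mu(I),\qquad\Theta(I)^2\Omega(I)\le\mu(I).
\end{equation}

For $I\in\sC(D)$ let $m(I)=2^{-2(N-s)n(D,I)}\mu(D)$. There is $B=B(N,s,C_X)$ such that
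\begin{equation}\label{eq:slow}
 m(\hat I)\le2^Bm(I).
\end{equation}
This is clear unless $I$ is a stopping child $D'$ of some $D$. In that case \eqref{eq:regular} and \eqref{eq:N} give $\mu(D')\gtrsim2^{-N\tau n(D,D')}\mu(D)\ge2^{-2(N-s)n(D,D')}\mu(D)$, which is what we need.

Fix an integer $\kappa>B+2s+d+1$. Our requirement on $\gamma$ is $\gamma\le1/(4\kappa)$. Define
\[
 \bar\beta(I)=\sum_{L\supseteq I}2^{-\kappa n(L,I)}\beta(L),\qquad\bar\omega(I)=\sum_{L\supseteq I}2^{-\kappa n(L,I)}\omega(L).
\]

\begin{lemma}\label{lem:size}
For $I\in\sC(D)$,
\[
 \Theta(I)^2\Omega(I)\lesssim2^{-n(D,I)}\mu(I),\qquad\bar\beta(I)^2\bar\omega(I)\lesssim m(I).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hyp2} for $D$,
\[
 \Theta(I)^2\Omega(I)\le2^{2sn(D,I)}\Big(\frac{\si(I)}{\si(D)}\Big)^2\mu(D).
\]
By \eqref{eq:corona}, this is at most $m(I)$. If instead we write $2=\tau+(2-\tau)$ in the exponent and use \eqref{eq:regular}, \eqref{eq:corona} and \eqref{eq:N}, we get the first assertion.

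Next we show that $\beta(L)^2\omega(L)\lesssim m(L)$ for every $L$. Let $L^{(i)}$, the $i$th ancestor of $L$, be the smallest one containing $3L\cap Q_0$. Then $\beta(L)\le2^{si}\Theta(L^{(i)})$. If $i\ge1$, then $L$ touches the boundary of $L^{(i-1)}$, and \eqref{eq:good} forces $n(L,J)\ge(i-1)(1/\gamma-1)$ for all $J\Subset L$. Hence, in all cases,
\[
 \beta(L)^2\omega(L)\lesssim2^{(2s+1-1/\gamma)i}\,\Theta(L^{(i)})^2\Omega(L^{(i)})\le2^{(2s+1+B-1/\gamma)i}m(L)\le m(L).
\]

If $L_1\subseteq L_2$, then $\beta(L_1)\le2^{sn(L_2,L_1)}\beta(L_2)$ and $\omega(L_1)\le2^{n(L_2,L_1)}\omega(L_2)$. Together with \eqref{eq:slow}, this gives
\[
 \beta(I^{(i)})^2\omega(I^{(j)})\lesssim2^{(2s+1+B)\max(i,j)}m(I).
\]
Multiply by $2^{-\kappa(i+j)}$ and sum. By Cauchy--Schwarz, the second assertion follows.
\end{proof}

Let $\zeta_I^2=\sum_{J\Subset I}2^{-n(I,J)/2}\|b_J\|_{L^2(\nu)}^2$, so that $\sum_I\zeta_I^2\lesssim1$. We say that $h$ is \emph{$a$-regular on $I$} if $\osc_Jh\lesssim2^{-3n(I,J)/4}a$ for all $J\Subset I$. In this case Cauchy--Schwarz gives
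\begin{equation}\label{eq:tame}
 H_I(h)\lesssim a^2\omega(I),\qquad|H_I(h,b)|\lesssim a\,\omega(I)^{1/2}\zeta_I .
\end{equation}
By \eqref{eq:kernel}, \eqref{eq:good} and $\gamma(s+1)\le\frac14$, we have
\begin{equation}\label{eq:outside}
 T\chi_E\text{ is $\si(E)\ell(I)^{-s}$-regular on $I$ whenever }E\subset Q_0\setminus I .
\end{equation}
The same holds for any other kernel satisfying \eqref{eq:kernel}.

\subsection{Testing functions with polynomial increments}

Write $|h|_I=\ell(I)\sup_I|\nabla h|$, with the Euclidean norm of the gradient.

\begin{lemma}\label{lem:v}
There are bounded functions $v_I$ on $Q_0$ such that $v_{I'}-v_I$ is a polynomial of degree less than $\kappa$ with $|v_{I'}-v_I|_I\lesssim\bar\beta(I)$, and such that, for $D\in\sS$,
\[
 H_D(v_D)\lesssim\mu(D),\qquad|H_D(v_D-T\chi_D,b)|\lesssim\mu(D)^{1/2}\zeta_D .
\]
\end{lemma}

\begin{proof}
Let $\phi_L(x,y)=\phi((x-y)/\ell(L))$ and $\psi_L(x)=\int_{Q_0}K(x,y)\phi_L(x,y)\ud\si(y)$. The difference $\rho_L=\psi_L-\psi_{L'}$ does not depend on the child $L'$. On $L$ it satisfies $|\partial^\alpha\rho_L|\lesssim\ell(L)^{-|\alpha|}\beta(L)$ for $|\alpha|\le\kappa$. Let $\pi_I$ denote the Taylor polynomial of degree $\kappa-1$ at the centre of $I$. For $L\supseteq I$, Taylor's formula gives
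\[
 |\rho_L-\pi_I\rho_L|_I+|\rho_L-\pi_{I'}\rho_L|_I\lesssim2^{-\kappa n(L,I)}\beta(L).
\]
Define
\[
 v_I=\psi_{Q_0}-\sum_{L\supsetneq I}\pi_I\rho_L=\psi_I+\sum_{L\supsetneq I}(\rho_L-\pi_I\rho_L).
\]
Then $v_I-v_{I'}=\pi_{I'}\rho_I+\sum_{L\supsetneq I}(\pi_{I'}-\pi_I)\rho_L$, which proves the first claim.

On $I$ we have
\[
 v_I-T\chi_I=\sum_{L\supsetneq I}(\rho_L-\pi_I\rho_L)-\int_IK(1-\phi_I)\ud\si+\int_{(3I\cap Q_0)\setminus I}K\phi_I\ud\si .
\]
The first two terms have $|\cdot|_I\lesssim\bar\beta(I)$, and \eqref{eq:outside} applies to the third. So $v_I-T\chi_I$ is $\bar\beta(I)$-regular on $I$. Since $m(D)=\mu(D)$, the remaining claims follow from \eqref{eq:tame}, Lemma~\ref{lem:size} and \eqref{eq:hyp2}.
\end{proof}

\subsection{Separation of the polynomial directions}\label{sec:bands}

This is the main step. Lemma~\ref{lem:tree} with $R=H$ and $\widetilde R=0$ would leave us with $\sum_DH_D(b)$, which is not under control. We therefore split $H$ into boundedly many pieces and apply the lemma to each.

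\begin{lemma}\label{lem:bands}
Let $Z_D=H_D(v_D,b)/\mu(D)$ for $D\in\sS$. Let $c_D\ge0$ satisfy $\sum_{D\subseteq D_0}c_D\lesssim\mu(D_0)$ for all $D_0\in\sS$. Then
\[
 \sum_{D\in\sS}\sum_{D'}\mu(D')(Z_{D'}-Z_D)^2+\sum_{D\in\sS}c_DZ_D^2\lesssim1 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a reference form.} Let $V$ be the space of polynomials of degree less than $\kappa$ modulo constants, and $k_0=\dim V$. On $V$ define
\[
 C_I(P)=A\sum_{L\subseteq I}\Big(\frac32\Big)^{n(I,L)}\bar\omega(L)\,\frac{\ell(L)^2}{|L|}\int_L|\nabla P|^2\ud x,
\]
where $A$ is a large constant. From $\bar\omega(I')=\omega(I')+2^{-\kappa}\bar\omega(I)$ we get $\bar\omega(I')\gtrsim\bar\omega(I)>0$ and $\sum_{I'}\bar\omega(I')\le\frac52\bar\omega(I)$. The $n$th generation thus contributes at most $A(15/16)^n\bar\omega(I)|P|_I^2$ to $C_I(P)$. By the equivalence of norms on $V$, it follows that $C_I(P)\eqsim A\bar\omega(I)|P|_I^2$ and $|P|_{I'}\eqsim|P|_I$. Also $H_I(P)\lesssim\omega(I)|P|_I^2$ by \eqref{eq:tame}. For a suitable $A$ we therefore have, on $V$,
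\begin{equation}\label{eq:C}
 H_I\le C_I,\qquad\sum_{I'}C_{I'}\le\tfrac23C_I,\qquad C_I\lesssim C_{I'} .
\end{equation}

\emph{Step 2: penalized forms.} Let $1\ge e_1(I)\ge\dots\ge e_{k_0}(I)\ge0$ be the eigenvalues of $H_I$ on $V$ relative to $C_I$. By \eqref{eq:C}, the inequality $H_{I'}\le H_I$ and the min-max principle, $e_k(I')\lesssim e_k(I)$. So there is a constant $\theta\in(0,\frac12]$ such that
\[
 \lambda_k(I):=e_k(I)^\theta\quad\text{satisfies}\quad\lambda_k(I')\le\tfrac32\lambda_k(I).
\]
Put $\lambda_0=1$ and $\lambda_{k_0+1}=0$. On $\mathcal H$ define $R_I^0=H_I$, $R_I^{k_0+2}=0$, and
\[
 R_I^k(a)=\inf_{P\in V}\big[H_I(a-P)+\lambda_k(I)C_I(P)\big],\qquad1\le k\le k_0+1 .
\]
If $P_i=P_{i,I}$ are $C_I$-orthonormal eigenvectors, then for these $k$
\begin{equation}\label{eq:spectral}
 R_I^k(a)=H_I(a)-\sum_{i:\,e_i(I)>0}\frac{H_I(a,P_i)^2}{e_i(I)+\lambda_k(I)} .
\end{equation}
Thus the $R_I^k$ are nonnegative quadratic forms, decreasing in $k$.

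The families $H_I$ and $\lambda_k(I)C_I$ are superadditive. Using the same $P$ for all children of $I$, we see that each family $R_I^k$ is superadditive on the dyadic tree, and hence also on $\sS$. Moreover,
\begin{equation}\label{eq:penalty}
 R_I^k(P)\le\lambda_k(I)C_I(P),\qquad P\in V,\quad0\le k\le k_0+1 .
\end{equation}

We have $H=\sum_{k=0}^{k_0+1}(R^k-R^{k+1})$. For each $k$ we will apply Lemma~\ref{lem:tree} on the tree $\sS$, with
\[
 R=R^k,\qquad\widetilde R=R^{k+1},\qquad\eps_D=\lambda_k(D)^{1/2},\qquad\mu_D=C\mu(D).
\]
It suffices to check its hypotheses and to show that $\Gamma\lesssim1$.

\emph{Step 3: the hypotheses.} By Lemma~\ref{lem:v}, $R_D^k(v_D)\le H_D(v_D)\lesssim\mu(D)$. Let $I\in\sC(D)$ and $j=n(D,I)$. By \eqref{eq:penalty} and Lemmas~\ref{lem:v} and~\ref{lem:size},
\[
 R_{I'}^k(v_{I'}-v_I)\lesssim\lambda_k(I)\bar\omega(I)\bar\beta(I)^2\lesssim\big(\tfrac32\big)^j2^{-2(N-s)j}\lambda_k(D)\mu(D).
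\]
Write $v_{D'}-v_D$ as the sum of the increments along the dyadic chain from $D$ to $D'$. Minkowski's inequality and superadditivity give
\begin{align*}
 \Big(\sum_{D'}R_{D'}^k(v_{D'}-v_D)\Big)^{1/2}
 &\le\sum_{j\ge0}\Big(\sum_{\substack{I\in\sC(D)\\n(D,I)=j}}\sum_{I'}R_{I'}^k(v_{I'}-v_I)\Big)^{1/2}\\
 &\lesssim\big(\lambda_k(D)\mu(D)\big)^{1/2},
\end{align*}
because there are at most $2^{jd}$ cubes $I$ at depth $j$ and $2(N-s)>d+1$.

\emph{Step 4: the bound for $\Gamma$.} Clearly $R_{Q_0}^k(b)\le1$. If $k=k_0+1$, then $\eps_D=0$ and we are done. Let $0\le k\le k_0$. At any cube, and for any $i$ with $e_i>0$,
\[
 \frac{\lambda_k^{1/2}}{e_i+\lambda_{k+1}}\le e_i^{\theta/2-1}.
\]
Indeed, if $i\le k$, then $\lambda_k\le e_i^\theta$. If $i>k$, then $\lambda_{k+1}\ge e_i^\theta$, and the left side is at most $e_i^{-\theta}\le e_i^{\theta/2-1}$. Since $R^k-R^{k+1}\le H-R^{k+1}$, formula \eqref{eq:spectral} gives
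\begin{equation}\label{eq:band}
 \lambda_k(I)^{1/2}(R_I^k-R_I^{k+1})(b)\le\sum_{i:\,e_i(I)>0}e_i(I)^{\theta/2-1}H_I(b,P_i)^2 .
\end{equation}

By goodness, a cube $J\Subset I$ with $n(I,J)=n_0+n$ satisfies $J\Subset L$ for some $L\subseteq I$ with $n(I,L)=n$. Hence $H_I(P_i)=e_i(I)$ and \eqref{eq:C} imply
\[
 \sum_{\substack{J\Subset I\\n(I,J)=n_0+n}}\|\Delta_JP_i\|_{L^2(\nu)}^2\le\min\big\{e_i(I),(\tfrac23)^n\big\}\le e_i(I)^{1-\theta/2}\big(\tfrac23\big)^{n\theta/2}.
\]
By Cauchy--Schwarz, the right side of \eqref{eq:band} is therefore at most
\[
 C\sum_{J\Subset I}\big(\tfrac23\big)^{(n(I,J)-n_0)\theta/4}\|b_J\|_{L^2(\nu)}^2 .
\]
The sum of this over all $I$ is $O(1)$. So $\Gamma\lesssim1$, as required.
\end{proof}

\subsection{Conclusion of the proof}

Let $x_I=H_I(T\chi_I,b)$ and $\delta_I=x_I-\sum_{I'}x_{I'}$. Only finitely many of these numbers are nonzero. Summation by parts gives $\Lambda=\sum_I(\ave f_I-\ave f_{Q_0})\delta_I=\Lambda_1+\Lambda_2$, where
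\[
 \Lambda_1=\sum_{D\in\sS}\sum_{D'}\big(\ave f_{D'}-\ave f_D\big)x_{D'},\qquad
 \Lambda_2=\sum_{D\in\sS}\sum_{I\in\sC(D)}\big(\ave f_I-\ave f_D\big)\delta_I .
\]

\emph{The sum $\Lambda_1$.} We have
\[
 \sum_D\sum_{D'}\big(\ave f_{D'}-\ave f_D\big)^2\mu(D')=\sum_D\|f^D\|_{L^2(\mu)}^2\le\|F\|_{L^2(\mu)}^2 .
\]
By Cauchy--Schwarz and Lemma~\ref{lem:v}, we may replace $x_{D'}$ by $\mu(D')Z_{D'}$. By Lemma~\ref{lem:bands}, we may then replace $Z_{D'}$ by $Z_D$. Each replacement costs $O(\|F\|_{L^2(\mu)})$.

Put $U^D=\Delta_{\sC(D)}U$ and $c_D=\int|U^D|^2U^{-1}\ud\si$. The function $f^D$ has $\si$-mean zero and is constant on each $D'$, so what remains is
\[
 \Big|\sum_DZ_D\int f^DU\ud\si\Big|=\Big|\sum_DZ_D\int f^DU^D\ud\si\Big|\le\Big(\sum_Dc_DZ_D^2\Big)^{1/2}\|F\|_{L^2(\mu)} .
\]
Applying \eqref{eq:weighted} to the function $U\chi_{D_0}$ and the weight $U^{-1}$, we get $\sum_{D\subseteq D_0}c_D\lesssim\mu(D_0)$. Thus Lemma~\ref{lem:bands} gives $|\Lambda_1|\lesssim\|F\|_{L^2(\mu)}$.

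\emph{The sum $\Lambda_2$.} By goodness, the form $\partial H_I=H_I-\sum_{I'}H_{I'}$ only involves cubes $J$ with $n(I,J)=n_0$. We have
\[
 \delta_I=(\partial H_I)(T\chi_I,b)+\sum_{I'}H_{I'}(T\chi_{I\setminus I'},b).
\]
Let $I\in\sC(D)$. From \eqref{eq:tame}, \eqref{eq:outside} and Lemma~\ref{lem:size}, we obtain
\begin{equation}\label{eq:inside}
 \sum_{I'}H_{I'}(T\chi_{I\setminus I'})\lesssim2^{-n(D,I)}\mu(I),
\end{equation}
and
\[
 |\delta_I|\lesssim\tilde c_I^{1/2}\zeta_I,\qquad\text{where}\quad\tilde c_I:=(\partial H_I)(T\chi_I)+2^{-n(D,I)}\mu(I).
\]

Let $Q\in\sC(D)$. For $I\subseteq Q$, write $T\chi_I$ as $T\chi_Q$ minus the functions $T\chi_{L\setminus L'}$ along the chain from $Q$ to $I$. Minkowski's inequality, \eqref{eq:hyp2} and \eqref{eq:inside} give
\begin{align*}
 \Big(\sum_{\substack{I\in\sC(D)\\I\subseteq Q}}(\partial H_I)(T\chi_I)\Big)^{1/2}
 &\le H_Q(T\chi_Q)^{1/2}+\sum_{j\ge0}\Big(\sum_{\substack{L\in\sC(D),\,L\subseteq Q\\n(Q,L)=j}}\sum_{L'}H_{L'}(T\chi_{L\setminus L'})\Big)^{1/2}\\
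 &\lesssim\mu(Q)^{1/2}.
\end{align*}
So $\sum_{I\in\sC(D),\,I\subseteq Q}\tilde c_I\lesssim\mu(Q)$ for all $Q\in\sC(D)$.

If $\si(I)=0$, then $\tilde c_I=0$. Otherwise $|\ave f_I-\ave f_D|=|\ave{f^D}_I|\le Mf^D$ on $I$. The usual level set proof of the Carleson embedding theorem now gives
\[
 \sum_{I\in\sC(D)}\tilde c_I\big(\ave f_I-\ave f_D\big)^2\lesssim\int(Mf^D)^2\ud\mu .
\]
Summing over $D$ and using $\sum_I\zeta_I^2\lesssim1$, we get $|\Lambda_2|\lesssim\|F\|_{L^2(\mu)}$. This proves \eqref{eq:Lambda}, hence Proposition~\ref{prop:key}, and hence \eqref{eq:main}.\qed

\section{Elliptic kernels, single cubes and maximal truncations}

\begin{proof}[End of the proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
It remains to prove \eqref{eq:elliptic}. By \eqref{eq:Krivine}, $\fT\le\fT_{\rm glob}\lesssim\|T\|$. So we only need $\cA\lesssim\fT_{\rm glob}$.

Given finitely many pairs $Q_i,Q_i^*$, choose a truncation that does not affect $K$ on any $Q_i^*\times Q_i$. Divide $Q_i$ into $n^d$ equal cubes $Q_{ij}$ with centres $y_{ij}$. If $n$ is large, depending only on the kernel, then
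\[
 |K(x,y)-K(x,y_{ij})|\le\tfrac12|K(x,y_{ij})|,\qquad x\in Q_i^*,\quad y\in Q_{ij}.
\]
Hence $\Theta(Q_i)\chi_{Q_i^*}\lesssim(\sum_j|T\chi_{Q_{ij}}|^2)^{1/2}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:scalar}]
For $p\le2\le q$, Minkowski's inequality gives
\[
 \|\{h_i\}\|_{L^q}^2\le\sum_i\|h_i\|_{L^q}^2,\qquad\sum_i\|f_i\|_{L^p}^2\le\|\{f_i\}\|_{L^p}^2,
\]
and similarly for $q'\le2\le p'$. This settles the strong type. For the weak type, the single cube versions of \eqref{eq:dualtest} and \eqref{eq:Muck} are the same as for the strong type, and they suffice because $L^q\subset L^{q,\infty}$ and $L^{q',1}\subset L^{q'}$. If $q>2$, then $L^{q/2,\infty}$ is normable. So the first inequality above also holds in $L^{q,\infty}$, up to a constant, which handles \eqref{eq:test}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maximal}]
Since $|Lf|\le T_\natural f$, the lower bound follows from \eqref{eq:Krivine}. In the elliptic case, also $\cA\lesssim\|T\|\le\|T_\natural\|$.

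For the upper bound, note that $T_{\eps_1,\eps_2}=T_{\eps_1,R}-T_{\eps_2,R}$. Exhausting the rational parameters by finite sets, we get $\|T_\natural\|\lesssim\sup_L\|L\|$. Fix a linearization $L$, and let $\eps_0=\frac12\min\eps(\cdot)$. The operator $L_0=T_{\eps_0,R}$ is also a linearization; let $K_0$ be its kernel.

On $\R^{d+1}$ define
\[
 \widetilde K\big((x,z),(y,z')\big)=K_0(x,y)\Big[1-\phi\Big(\frac{x-y}{z-z'}\Big)\Big],
\]
where the bracket is $1$ if $z=z'$. As a function of $(x-y,z-z')$, the bracket is homogeneous of degree zero and smooth away from the origin. It vanishes unless $|z-z'|\le2|x-y|$. Thus $\widetilde K$ is a smooth kernel of order $s$, with constants independent of $L$. It is unchanged by all sufficiently wide truncations.

Let $\tilde\si=\si\times\delta_0$. Let $\tilde w$ be the sum of $w\times\delta_0$ and the image of $w$ under $x\mapsto(x,\eps(x))$. Since $2\eps_0\le\eps(x)\le R/2$, the associated operator satisfies
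\[
 \widetilde Tf(x,0)=L_0f(x),\qquad\widetilde Tf(x,\eps(x))=Lf(x).
\]
We apply \eqref{eq:main} to this single operator and the measures $\tilde\si,\tilde w$.

A cube of $\R^{d+1}$ that misses the hyperplane $z=0$ contributes nothing to the left sides of \eqref{eq:test}--\eqref{eq:Muck}. The other cubes are $\widetilde Q=Q\times[t',t)$ with $t'\le0<t$. For these, $\widetilde T\chi_{\widetilde Q}$ equals $L_0\chi_Q$ and $L\chi_Q$ on the two parts of $\tilde w$, and
\[
 \widetilde T^*\chi_{\widetilde Q}(y,0)=L_0^*\chi_Q(y)+L^*\chi_{Q\cap\{\eps(\cdot)<t\}}(y).
\]
As $\tilde w\ge w\times\delta_0$, the two testing constants of $\widetilde T$ are $O(\fT_\natural)$ and $O(\fT_\natural^*)$.

Finally, $\si(\{x\})=0$ for $w$-almost every $x$, because there are no common atoms. Hence
\[
 \tilde\si(\widetilde Q)\ell(Q)^{-s}\chi_{\widetilde Q^*}(x,z)\lesssim A_{5\ell(Q)}\chi_Q(x)\qquad\tilde w\text{-a.e.}
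\]
By Lemma~\ref{lem:Muck}, the Muckenhoupt constant of $(\tilde\si,\tilde w)$ is $O(\cA)$. We conclude that $\|L\|\lesssim\cA+\fT_\natural+\fT_\natural^*$.

For $p\le2\le q$ and the strong type, the conditions reduce to single cubes as in Corollary~\ref{cor:scalar}. These follow from the conditions in the statement, since $|L\chi_Q|\le T_\natural\chi_Q$ and
\[
 \Big|\int_Qf\,L^*\chi_E\ud\si\Big|\le\int_QT_\natural(f\chi_Q)\ud w,\qquad E\subseteq Q .
\]
The stated conditions are necessary by $\cA\lesssim\|T_\natural\|$ and H\"older's inequality.
\end{proof}

\section{Examples}

\subsection{Kernels}
Let $|\cdot|_2$ be the Euclidean norm. The vector Riesz kernel $(x-y)/|x-y|_2^{s+1}$ is smooth and elliptic for every $d\ge1$ and $s>0$. So are the Cauchy kernel $(z-\zeta)^{-1}$ and the Beurling kernel $(z-\zeta)^{-2}$ in the plane. For all these, \eqref{eq:elliptic} determines the strong and weak type norms up to constants.

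A single Riesz transform in dimension $d\ge2$ is not elliptic. Indeed, the first one vanishes if both measures live on the hyperplane $x_1=0$. For such kernels the finiteness of $\cA$ is a hypothesis, under which \eqref{eq:main} characterizes boundedness by testing. We make no claim for kernels that are merely H\"older continuous.

\subsection{Weights and sharp truncations}
Let $u$ and $v^{1-p'}$ be locally integrable weights. The classical inequalities $L^p(v\ud x)\to L^q(u\ud x)$ and $L^p(v\ud x)\to L^{q,\infty}(u\ud x)$ are the case $\si=v^{1-p'}\ud x$, $w=u\ud x$ of Theorem~\ref{thm:main}.

The sharp truncation of $T$ to $\eps<|x-y|<R$ differs from $T_{\eps,R}$ by an operator dominated by $C(A_\eps+A_R)$. By Lemma~\ref{lem:Muck}, Theorems~\ref{thm:main} and~\ref{thm:general} therefore hold for sharp truncations as well.

\begin{thebibliography}{99}

\bibitem{ALSU} M. Alexis, J. L. Luna-Garcia, E. Sawyer and I. Uriarte-Tuero, \emph{The scalar $T1$ theorem for pairs of doubling measures fails for Riesz transforms when $p\ne2$}, preprint, 2023.

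\bibitem{CF} R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974).

\bibitem{Cr} J. Creekmore, \emph{Type and cotype in Lorentz $L_{pq}$ spaces}, Indag. Math. 43 (1981).

\bibitem{CT} A. Culiuc and S. Treil, \emph{The Carleson embedding theorem with matrix weights}, Int. Math. Res. Not. (2019).

\bibitem{HMW} R. Hunt, B. Muckenhoupt and R. Wheeden, \emph{Weighted norm inequalities for the conjugate function and Hilbert transform}, Trans. Amer. Math. Soc. 176 (1973).

\bibitem{Hy12} T. Hyt\"onen, \emph{The sharp weighted bound for general Calder\'on--Zygmund operators}, Ann. of Math. 175 (2012).

\bibitem{Hy18} T. Hyt\"onen, \emph{The two-weight inequality for the Hilbert transform with general measures}, Proc. Lond. Math. Soc. 117 (2018).

\bibitem{HLS} T. Hyt\"onen, K. Li and E. Sawyer, \emph{Restricted testing for positive operators}, arXiv:1809.04873.

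\bibitem{HP} T. Hyt\"onen and C. P\'erez, \emph{Sharp weighted bounds involving $A_\infty$}, Anal. PDE 6 (2013).

\bibitem{HPTV} T. Hyt\"onen, C. P\'erez, S. Treil and A. Volberg, \emph{Sharp weighted estimates for dyadic shifts and the $A_2$ conjecture}, J. Reine Angew. Math. 687 (2014).

\bibitem{HV} T. Hyt\"onen and E. Vuorinen, \emph{A two-weight inequality between $L^p(\ell^2)$ and $L^p$}, Ann. Acad. Sci. Fenn. Math. 43 (2018).

\bibitem{Ja} B. Jawerth, \emph{Weighted inequalities for maximal operators: linearization, localization and factorization}, Amer. J. Math. 108 (1986).

\bibitem{KLW} N. Kalton, E. Lorist and L. Weis, \emph{Euclidean structures and operator theory in Banach spaces}, Mem. Amer. Math. Soc. 288 (2023).

\bibitem{La14} M. Lacey, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. 163 (2014).

\bibitem{La17} M. Lacey, \emph{An elementary proof of the $A_2$ bound}, Israel J. Math. 217 (2017).

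\bibitem{LSSU} M. Lacey, E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. 163 (2014).

\bibitem{LSU} M. Lacey, E. Sawyer and I. Uriarte-Tuero, \emph{A characterization of two weight norm inequalities for maximal singular integrals with one doubling measure}, Anal. PDE 5 (2012).

\bibitem{LSSW} J. Li, C.-Y. Shen, E. Sawyer and B. Wick, \emph{Two-weight $T1$ theorem for fractional Riesz transforms: one measure supported on a $C^{1,\mathrm{Dini}}$ curve}, arXiv:2610.16123.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces II}, Springer, 1979.

\bibitem{MW} B. Muckenhoupt and R. Wheeden, \emph{Two weight function norm inequalities for the Hardy--Littlewood maximal function and the Hilbert transform}, Studia Math. 55 (1976).

\bibitem{NTV} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).

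\bibitem{RSW} R. Rahm, E. Sawyer and B. Wick, \emph{Weighted Alpert wavelets}, J. Fourier Anal. Appl. 27 (2021).

\bibitem{RdF} J. L. Rubio de Francia, \emph{Factorization theory and $A_p$ weights}, Amer. J. Math. 106 (1984).

\bibitem{Sa82} E. Sawyer, \emph{A characterization of a two-weight norm inequality for maximal operators}, Studia Math. 75 (1982).

\bibitem{Sa88} E. Sawyer, \emph{A characterization of two weight norm inequalities for fractional and Poisson integrals}, Trans. Amer. Math. Soc. 308 (1988).

\bibitem{SSU} E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{A two weight theorem for fractional singular integrals with an energy side condition, quasicube testing and common point masses}, arXiv:1505.07816.

\bibitem{SW1} E. Sawyer and B. Wick, \emph{Two weight $L^p$ inequalities for fractional vector Riesz transforms and doubling measures}, arXiv:2211.01920.

\bibitem{SW2} E. Sawyer and B. Wick, \emph{The Hyt\"onen--Vuorinen $L^p$ conjecture for the Hilbert transform, with an extended energy side condition, when $4/3<p<4$ and the measures share no point masses}, arXiv:2308.10733.

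\bibitem{TTV} C. Thiele, S. Treil and A. Volberg, \emph{Weighted martingale multipliers in the non-homogeneous setting and outer measure spaces}, Adv. Math. 285 (2015).

\bibitem{Vu} E. Vuorinen, \emph{Two-weight $L^p$-inequalities for dyadic shifts and the dyadic square function}, Studia Math. 237 (2017).

\end{thebibliography}

\end{document}
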